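\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\renewcommand{\O}{\mathcal O}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\conv}{conv}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Local Limits of Non-Intersecting Brownian Motions]{The Three Classes of Local Limits of Non-Intersecting Brownian Motions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider non-intersecting Brownian motions with arbitrary starting and ending points, and ask which processes can appear when one zooms in at an interior time. With no assumption on the endpoints, we prove that every limiting line ensemble is determinantal, and that the derivative $(\partial_x+\partial_y)K$ of its space-time correlation kernel has rank at most two. The rank is zero exactly for the extended sine kernels. It is one for the Airy and Pearcey kernels and two for the tacnode kernel, and no tuning of the endpoints leads to a higher rank. The rank can be read off from the mean counting function, which solves an explicit equation of Monge--Amp\`ere type if and only if the rank is at most one. We also prove that a limit is the sine, Airy or Pearcey process as soon as it has the mean counting function of that process. The proofs replace asymptotic analysis by counting zeros of solutions of the heat equation.
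\end{abstract}

\maketitle

\section{Introduction and Main Results}

Non-intersecting Brownian motions (NIBM) go back to Dyson \cite{Dyson}, who found them as the eigenvalues of a Hermitian Brownian motion. When the number of paths is large, their microscopic behavior is described by processes which recur throughout random matrix theory, random tilings and random growth. One finds the extended sine process in the bulk \cite{Joh01}, the Airy line ensemble at an edge \cite{CH}, and the Pearcey process where a gap closes \cite{TW}. If the ending points are prescribed as well, two groups of paths may touch, which gives the tacnode process \cite{DKZ,Joh13,FV}. A few exceptional endpoints suffice to deform the limits into whole families of new ones \cite{ADvM,AFvM}.

Which limit appears depends on the endpoints in a delicate way. Claeys, Neuschel and Venker \cite{CNV} studied initial densities which vanish at an interior point. They showed that a non-local condition decides between the Pearcey process and the Airy line ensemble, and that the latter then occurs with no macroscopic gap nearby. They also pointed out that the variety of possible limits stands in the way of a classification of the initial conditions. A further limit, between Airy and Pearcey, was found afterwards in \cite{NV}. One may therefore wonder whether ever finer tuning of the endpoints produces ever more complicated processes, or whether all limits share a common structure.

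In this paper we show that they do. It is known from the explicit formulas that the derivative of the correlation kernel under a spatial translation has rank $0$ for the sine kernel, rank $1$ for the Airy and Pearcey kernels, and rank $2$ for the tacnode kernel. We prove that \emph{every local limit of NIBM, for arbitrary starting and ending points, falls into one of these three classes}.

Let us now describe the setting. Let $X_1<\dots<X_n$ be $n\geq4$ standard Brownian bridges which start at $a_1<\dots<a_n$ at time $-S$, end at $b_1<\dots<b_n$ at time $T$, and are conditioned not to intersect. All of these data may depend on $n$. The family of such systems is invariant under translations, Brownian scaling and the addition of a linear drift. We may thus suppose that the zoom has already been performed, and look at a bounded neighborhood of the origin.

\medskip
\paragraph{\bf Assumption 1.} As $n\to\infty$, we have $S\to\infty$ and $T\to\infty$.

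\medskip
This says that, on the microscopic time scale, the point of observation is far from the initial and the final time. By a \emph{line ensemble} we mean a random family of continuous functions $\gamma:\R\to\R$ with disjoint graphs, of which only finitely many meet any compact set. There need not be a highest or a lowest curve. We identify it with $t\mapsto\sum_\gamma\delta_{\gamma(t)}$, an element of $C(\R,\mathcal M)$, where $\mathcal M$ is the space of Radon measures on $\R$ with the vague topology. The paths $X_i$ are extended as constants outside $[-S,T]$.

\medskip
\paragraph{\bf Assumption 2.} As $n\to\infty$, the process $t\mapsto\sum_i\delta_{X_i(t)}$ converges in law in $C(\R,\mathcal M)$ to a line ensemble $\cL$, which has at least two curves with positive probability.

\medskip
We call any such $\cL$ a \emph{local limit}. Nothing is required of the points $a_i$ and $b_j$: they need not have a limiting distribution, and outliers are allowed on all scales. Systems with coinciding endpoints, and the process with free ends studied in \cite{CNV}, are weak limits of the systems above. By a diagonal argument, their local limits are included.

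We write $P=(s,x)$ and $Q=(t,y)$ for points of the plane, and set $p(s,x):=(2\pi s)^{-1/2}e^{-x^2/(2s)}$ for $s>0$ and $p(s,x):=0$ for $s\leq0$. Let
\[
\phi_i(P):=p(s+S,x-a_i),\qquad \psi_j(Q):=p(T-t,y-b_j),\qquad G_{ji}:=p(S+T,b_j-a_i).
\]
The space-time correlation functions are determinantal (see Appendix \ref{app}), with kernel
\begin{equation}\label{def:Kn}
K_n(P,Q):=R_n(P,Q)-p(P-Q),\qquad R_n(P,Q):=\sum_{i,j=1}^n\phi_i(P)(G^{-1})_{ij}\psi_j(Q).
\end{equation}
We say that $K(P,Q)=R(P,Q)-p(P-Q)$ is a \emph{limit kernel} if, for some data satisfying Assumption 1, a subsequence of $R_n$ converges to $R$ locally uniformly on $\R^2\times\R^2$, and if
\begin{equation}\label{def:Delta}
\Delta(P,Q):=\big(K\,\partial_x\partial_yK-\partial_xK\,\partial_yK\big)(P,Q)\neq0\qquad\text{for all }P\neq Q.
\end{equation}
The kernels $K_n$ are not Hermitian, and bounds on their correlation functions do not by themselves bound them. Our first result is that convergence of the paths nevertheless forces convergence of the kernels.

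\begin{thm}\label{thm:compact}
Suppose that Assumptions 1 and 2 hold. Then every subsequence of $(K_n)$ has a further subsequence which converges to a limit kernel $K$, and $\cL$ is determinantal with kernel $K$.
\end{thm}

A real function $f(s,x)$ is \emph{caloric} if $\partial_sf=\frac12\partial_x^2f$, and \emph{backward caloric} if $\partial_sf=-\frac12\partial_x^2f$. A \emph{multiple zero} of $f$ is a point where $f=\partial_xf=0$. Our main result reads as follows.

\begin{thm}\label{thm:main}
Let $K=R-p$ be a limit kernel.
\begin{enumerate}
\item There are a number $r\in\{0,1,2\}$, caloric functions $u_1,\dots,u_r$ and backward caloric functions $v_1,\dots,v_r$ on $\R^2$ such that
\begin{equation}\label{eq:main}
(\partial_x+\partial_y)K(P,Q)=\sum_{k=1}^ru_k(P)v_k(Q).
\end{equation}
No non-trivial linear combination of the $u_k$, or of the $v_k$, has a multiple zero.
\item We have $r=0$ if and only if $K$ is an extended sine kernel, that is,
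\begin{equation}\label{def:sine}
R(P,Q)=\frac1{2\pi i}\int_{\bar z}^{z}e^{\zeta(x-y)+\zeta^2(s-t)/2}\,d\zeta\qquad\text{for some $z$ with }\operatorname{Im}z>0.
\end{equation}
\end{enumerate}
\end{thm}

\begin{rmk}\leavevmode
\begin{enumerate}
\item The extended Airy and Pearcey kernels are given by
\begin{equation}\label{def:AP}
R(P,Q)=\frac1{(2\pi i)^2}\int_\Sigma d\zeta\int_\Gamma d\omega\,
\frac{e^{\Phi(\omega)+s\omega^2/2+x\omega-\Phi(\zeta)-t\zeta^2/2-y\zeta}}{\zeta-\omega}.
\end{equation}
In the Airy case, $\Phi(\omega)=-\omega^3/3$, the contour $\Sigma$ runs from $\infty e^{-i\pi/3}$ to $\infty e^{i\pi/3}$, and $\Gamma$ runs from $\infty e^{-2i\pi/3}$ to $\infty e^{2i\pi/3}$. In the Pearcey case, $\Phi(\omega)=\omega^4/4$, $\Sigma=i\R$, and $\Gamma$ consists of two curves from $\pm\infty e^{i\pi/4}$ to $\pm\infty e^{-i\pi/4}$. The contours are disjoint. The derivative in \eqref{eq:main} cancels the denominator, so $r=1$. For the tacnode kernel, a translation amounts to a change of parameters, and a formula of Delvaux \cite{Del} gives $r=2$.
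\item The bound on the rank only emerges in the limit. For finite $n$, the rank of $(\partial_x+\partial_y)K_n$ is $2n$, see Lemma \ref{lem:sym}. For the process with free ends, the double contour integral used in \cite{CNV} shows that $(x-y+(s+S)\partial_x+(t+S)\partial_y)K_n$ has rank one, which gives $r\leq1$ directly. With general ending points, this last kernel has rank $n$.
\end{enumerate}
\end{rmk}

The rank bound makes the limits rigid enough to be recognized from first moments. Consider the mean counting function
\[
H_n(t,x):=\E\,\#\{i:X_i(t)\leq x\}-\E\,\#\{i:X_i(0)\leq0\}.
\]
If $R_n\to R$, then $H_n$ converges to the function $H$ defined by $H(0,0)=0$ and
\begin{equation}\label{def:H}
H_x(P)=R(P,P),\qquad H_t(P)=\tfrac12\big((\partial_x-\partial_y)R\big)(P,P),
\end{equation}
see Appendix \ref{app}. We call $H$ the mean counting function of $K$. Its derivative $H_x$ is the density of paths.

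\begin{cor}\label{cor:MA}
Let $K$ be a limit kernel. If $r\leq1$, then
\begin{equation}\label{eq:MA}
H_{tt}H_{xx}-H_{tx}^2=\tfrac14\big(H_{xx}H_{xxxx}-H_{xxx}^2\big)
\end{equation}
at every point of the plane. If $r=2$, then \eqref{eq:MA} holds at no point. If the density is constant on some non-empty open subset of the plane, then $K$ is an extended sine kernel.
\end{cor}

\begin{thm}\label{thm:criterion}
Let $K_*$ be an extended sine, Airy or Pearcey kernel, with mean counting function $H_*$. Then every limit kernel with mean counting function $H_*$ equals $K_*$. Under Assumptions 1 and 2, the ensemble $\cL$ is determinantal with kernel $K_*$ if and only if $H_n\to H_*$ pointwise.
\end{thm}

\begin{rmk}\leavevmode
\begin{enumerate}
\item Given the existence of a local limit, Theorem \ref{thm:criterion} is a necessary and sufficient condition for sine, Airy and Pearcey statistics which is valid for all endpoints. All multi-time correlations follow from the one-point function, and no rate of convergence is needed.
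\item We do not give an explicit list of the kernels with $r=1$ or $r=2$, and we do not prove an analog of Theorem \ref{thm:criterion} for the tacnode kernel. Nor do we address the question which data satisfy Assumption 2.
\end{enumerate}
\end{rmk}

We close the introduction by comparing our results with earlier work. For NIBM with free ends, and for related matrix models, there are general sufficient conditions for convergence to a given limit. See \cite{Joh01} for the bulk, \cite{CP,HXX} for edges, \cite{CP,EKS} for cusps, and \cite{CNV,NV} for vanishing initial densities. Assiotis and Li \cite{AL} describe the limits of this process in terms of Laguerre--P\'olya functions when the initial time stays fixed, a regime complementary to Assumption 1. Much less is known when both ends are prescribed. The macroscopic shape follows from \cite{GZ}, and Huang \cite{Huang} proved Airy statistics at the edge under regularity assumptions on the endpoints. The tacnode limits \cite{DKZ,Joh13,FV} concern two starting and two ending points. The closest precursor of Theorem \ref{thm:main} is the rank two property of the tacnode kernel, which Delvaux \cite{Del} obtained from a $4\times4$ Riemann--Hilbert problem and from Airy resolvent formulas.

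Another line of work characterizes one particular process. Aggarwal and Huang \cite{AH} proved that a Brownian Gibbs ensemble whose top curve is close to a parabola is the Airy line ensemble, up to an affine shift. This is a stronger characterization than the Airy case of Theorem \ref{thm:criterion}. It does not apply to ensembles without a top curve, such as the sine, Pearcey and tacnode processes. Bourgade and Huang \cite{BH} characterize random matrix point processes by a hierarchy of loop equations. We are not aware of an earlier result which determines a structure common to the kernels of all local limits.

Our main tools are Sturm's theorem on zeros of caloric functions \cite{Ang} and total positivity \cite{GK,Kar}. Moving a single endpoint changes $K_n$ by a kernel of rank one, and Sturm's theorem gives the resulting $2n$ kernels a rigid sign pattern. By Galilean invariance, the starting points alone and the ending points alone each account, in the limit, for the whole derivative \eqref{eq:main}. The sign pattern permits this only if the derivative is carried by the places where the two groups meet on the boundary of the strip. There are two such places, $x=+\infty$ and $x=-\infty$, and this is the reason for the bound $r\leq2$. The way in which we deduce injectivity and a maximum principle from zero counting is inspired by the Rad\'o--Kneser--Choquet theorem on harmonic maps and by the T-graphs of dimer theory \cite{KS}.

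Section \ref{sec:zeros} contains the zero counting and a compactness result which follows from it. Theorem \ref{thm:compact} is proved in Section \ref{sec:compact}, and the rank bound in Section \ref{sec:rank}. Section \ref{sec:sine} treats the sine case, and Section \ref{sec:AP} the Airy and Pearcey cases. Appendix \ref{app} collects what we need about correlation functions.

\section{Zeros of Caloric Functions}\label{sec:zeros}

We write $[f,g]:=f\,\partial_xg-g\,\partial_xf$ for the Wronskian in the space variable, and call $(f,\partial_xf)(P)$ the \emph{jet} of $f$ at $P$. A \emph{jet functional} at $P$ is a linear function of the jet. For a kernel $A(P,Q)$ and jet functionals $m,\ell$, we let $mA$ act on the first argument and $A\ell$ on the second. The closed square with center $Q$ and side $2\e$ is denoted by $B_\e(Q)$. We use the following classical facts.

\begin{enumerate}
\item[(F1)] Caloric functions are analytic in $x$. For bounded $\e$, each derivative at $Q$ is at most $C\e^{-C}$ times the $L^1$ norm on $B_\e(Q)$. Hence locally uniform convergence implies convergence of all derivatives.
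\item[(F2)] For $s>0$, the convolution of $p(s,\cdot)$ with a non-zero finite signed measure has at most as many zeros, counted with multiplicity, as the measure has sign changes \cite{Kar}.
\item[(F3)] If caloric functions $f_j$ converge to $f$ near $P$, and $f$ has a multiple zero of finite order in $x$ at $P$, then for large $j$ the functions $f_j$ have multiple zeros tending to $P$.
\item[(F4)] If $f,g$ are caloric on $\R^2$, $f$ has no multiple zero, and $[f,g]\equiv0$, then $g$ is a constant multiple of $f$.
\end{enumerate}
For (F3), recall that a zero of order $k\geq2$ comes from $k$ simple zeros just before and leaves at most one simple zero just after \cite{Ang}. Without multiple zeros, the number of zeros of $f_j$ near $P$ would be constant in time. For (F4), analyticity gives $g=c(s)f$, and the heat equation gives $c'=0$.

\subsection{Dependence on the Endpoints}
Let $\dot\phi_i:=\partial\phi_i/\partial a_i$ and $\dot\psi_j:=\partial\psi_j/\partial b_j$, and define
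\begin{align*}
\omega_j&:=\sum_i\phi_i(G^{-1})_{ij},&\chi_i&:=\dot\phi_i-\sum_j\dot\phi_i(T,b_j)\,\omega_j,\\
\omega_i^*&:=\sum_j(G^{-1})_{ij}\psi_j,&\chi_j^*&:=\dot\psi_j-\sum_i\dot\psi_j(-S,a_i)\,\omega_i^*.
\end{align*}
At the ending points we then have
\begin{equation}\label{eq:final}
\omega_j(T,b_k)=\delta_{jk},\qquad\chi_i(T,b_k)=0,\qquad K_n((T,b_k),Q)=0.
\end{equation}
We list these functions in the order in which the endpoints are met along the boundary of the strip $\Omega_n:=(-S,T)\times\R$. For $1\leq i\leq n$ we set
\[
U_{n+1-i}:=(-1)^i\chi_i,\quad U_{n+i}:=(-1)^i\omega_i,\qquad V_{n+1-i}:=(-1)^i\omega_i^*,\quad V_{n+i}:=(-1)^i\chi_i^*.
\]
Both lists are linearly independent. Reversing time exchanges the two arguments of $K_n$, and exchanges $(U_1,\dots,U_{2n})$ with $(V_{2n},\dots,V_1)$. Every statement about the first argument therefore has a counterpart for the second. Let
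\[
D_n:=(\partial_x+\partial_y)R_n,\qquad N_n:=(x-y+s\partial_x+t\partial_y)R_n.
\]

\begin{lemma}\label{lem:sym}
The kernels $M^{\rm in}:=\sum_{k\leq n}U_k(P)V_k(Q)$ and $M^{\rm out}:=\sum_{k>n}U_k(P)V_k(Q)$ satisfy
\[
(S+T)M^{\rm in}=N_n-TD_n,\qquad(S+T)M^{\rm out}=-N_n-SD_n.
\]
In particular, $D_n(P,Q)=-\sum_{k=1}^{2n}U_k(P)V_k(Q)$.
\end{lemma}

\begin{proof}
Differentiating \eqref{def:Kn} gives $\partial R_n/\partial a_i=\chi_i(P)\omega_i^*(Q)$ and $\partial R_n/\partial b_j=\omega_j(P)\chi_j^*(Q)$. Moving all endpoints by $\e$ translates $R_n$, so $M^{\rm in}+M^{\rm out}=-D_n$. Moving the $a_i$ by $-\e S$ and the $b_j$ by $\e T$ replaces $R_n$ by
\begin{equation}\label{eq:Galilei}
e^{-\e(x-y)+\e^2(s-t)/2}R_n\big((s,x-\e s),(t,y-\e t)\big),
\end{equation}
so $TM^{\rm out}-SM^{\rm in}=-N_n$. It remains to solve these two equations.
\end{proof}

\subsection{Counting Multiple Zeros}
For $Q\in\Omega_n$, let
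\[
E_n(Q):=\spn\big(K_n(\cdot,Q),\partial_yK_n(\cdot,Q)\big),
\]
and define $E(Q)$ in the same way for a limit kernel. The non-zero elements of these spaces are caloric away from $Q$ and unbounded near $Q$. Multiple zeros are counted in $\Omega_n$ with such singular points removed. For a real sequence $c$, let $\var(c)$ be its number of sign changes, zeros being ignored.

\begin{lemma}\label{lem:Sturm}
Let $Q\neq Q'$, $F\in E_n(Q)\setminus\{0\}$ and $F'\in E_n(Q')$. Let $c\in\R^{2n}\setminus\{0\}$ with $\var(c)\leq1$, and put $U:=\sum_kc_kU_k$.
\begin{enumerate}
\item $F$ has no multiple zero, and $F+F'$ has at most one.
\item $U$ has no multiple zero. If $(c_1,\dots,c_n)\neq0$, then $F+U$ has at most one.
\end{enumerate}
\end{lemma}

\begin{proof}
Each function $f$ in question is the sum of a combination $f_0$ of the $\phi_i$ and $\dot\phi_i$, and of $q\leq2$ non-zero source terms of the form $\alpha p(\cdot-Q)+\beta\partial_xp(\cdot-Q)$. At the time $t$ of a source, $\alpha\delta_y+\beta\delta_y'$ is added to $f(t,\cdot)$. We can approximate this by deleting $f(t,\cdot)$ on a short interval around $y$ and inserting two point masses there. Hence a source raises the number of sign changes by at most two.

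We have $f_0\neq0$. This is clear in part (2). In part (1), $f(T,\cdot)$ has $n\geq4$ zeros by \eqref{eq:final}, whereas $f_0=0$ would allow at most three. Gaussians with distinct centers or variances, together with their first derivatives, are linearly independent. So $f(s,\cdot)\not\equiv0$ for every $s$, and all zeros have finite order.

Let $Z_0$ bound the number of sign changes of $f$ just after time $-S$, and suppose that $f$ has at least $\nu$ multiple zeros. A zero of order $k\geq2$ accounts for at most $k-2$ sign changes. By (F2), the number $Z_T$ of zeros of $f(T,\cdot)$ therefore satisfies
\begin{equation}\label{eq:count}
Z_T\leq Z_0+2q-2\nu.
\end{equation}
In part (1), $f_0$ is a combination of the $\phi_i$, so we can take $Z_0=n-1$. As $Z_T\geq n$, we get $\nu\leq q-1$.

In part (2), by (F3) we may perturb $c$ so that no entry vanishes, keeping $\var(c)\leq1$. Write $U=\sum_i\alpha_i\chi_i+\sum_j\beta_j\omega_j$. Approximating $\dot\phi_i$ by a difference quotient, we see that the initial data of $f_0$ are a limit of point masses with the signs of $-\alpha_1,\alpha_1,\dots,-\alpha_n,\alpha_n$. Thus we can take
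\[
Z_0=n+\var(c_1,\dots,c_n).
\]
At time $T$, the terms $\alpha_1\dot\phi_1$ and $\alpha_n\dot\phi_n$ dominate as $x\to-\infty$ and $x\to+\infty$, respectively. By \eqref{eq:final}, $f(T,\cdot)$ takes successively the signs of $-\alpha_1,\beta_1,\dots,\beta_n,\alpha_n$. Reversing every second sign in this sequence gives $c_n,c_{n+1},\dots,c_{2n},-c_1$, and so
\[
Z_T\geq n+1-\var(c_n,\dots,c_{2n},-c_1).
\]
Since $\var(c_1,\dots,c_{2n},-c_1)=1$, we obtain $Z_T\geq Z_0$. Now \eqref{eq:count} gives $\nu\leq q$.
\end{proof}

\begin{lemma}\label{lem:sign}
At each point of $\Omega_n$, the Wronskians $[U_k,U_l]$, $k<l$, are non-zero and all have the same sign. The same holds for the $[V_k,V_l]$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:Sturm} (2), every non-trivial linear relation between the jets of the $U_k$ has at least two sign changes. So any two jets are independent. For $j<k<l$, the jets satisfy the relation with coefficients $[U_k,U_l]$, $-[U_j,U_l]$, $[U_j,U_k]$. These must alternate, which proves the claim. For the $V_k$, reverse time.
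\end{proof}

\subsection{A Maximum Principle}
A \emph{Sturm plane} on an open set $\Omega$ is a two-dimensional space $E$ of caloric functions on $\Omega$ whose non-zero elements have no multiple zeros. Equivalently, the Wronskian of a basis vanishes nowhere. For a function $F$, let $\pi_F(P)\in E$ be the element which has the same jet as $F$ at $P$. We call $E$ \emph{admissible} for $K$ if
\begin{equation}\label{def:adm}
\pi_F(\Omega\setminus B)\subset\conv\pi_F(\partial B)\qquad\text{for all }B=B_\e(Q)\subset\Omega\text{ and }F\in E(Q),
\end{equation}
where $\conv$ is the convex hull. Admissibility for $K_n$ is defined with $E_n(Q)$ in place of $E(Q)$. The property is preserved when the kernels and the bases converge, provided that the limiting Wronskian has no zeros.

\begin{lemma}\label{lem:adm}
Let $Q_0\in\Omega_n$. The space $E_n(Q_0)$ on $\Omega_n\setminus\{Q_0\}$, and the space
\[
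\mathcal D_n(Q_0):=\{D_n\ell:\ \ell\text{ is a jet functional at }Q_0\}
\]
on $\Omega_n$, are admissible Sturm planes for $K_n$. For a limit kernel $K$, the space $E(Q_0)$ is an admissible Sturm plane on $\R^2\setminus\{Q_0\}$.
\end{lemma}

\begin{proof}
We have $D_n\ell=-\sum_k\ell(V_k)U_k$. By Lemma \ref{lem:sign}, the jets of the $V_k$ at $Q_0$ turn monotonically through less than half a turn. For $\ell\neq0$, the sequence $\ell(V_k)$ thus has at most one zero entry and at most one sign change. Let $E$ be either of the first two spaces, and $\Omega$ its domain. Lemma \ref{lem:Sturm} shows that $E$ is a Sturm plane. It also shows that $F-f$ has at most one multiple zero for $Q\in\Omega$, $F\in E_n(Q)\setminus\{0\}$ and $f\in E$. In other words, the continuous map $\pi_F:\Omega\setminus\{Q\}\to E$ is injective.

Hence $\pi_F(\partial B)$ is a Jordan curve. The image of the punctured interior of $B$ is connected, avoids this curve, and is unbounded because $F$ is. So it lies outside the curve. By invariance of domain, the image of a neighborhood of $\partial B$ contains points inside the curve, and these must come from $\Omega\setminus B$. As $\Omega\setminus B$ is connected, its whole image lies inside. This proves \eqref{def:adm}. The last assertion follows by taking limits, using \eqref{def:Delta}.
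\end{proof}

The next result is a Harnack principle for admissible planes.

\begin{prop}\label{prop:Harnack}
Let $K$ be a limit kernel. Let $K^{(j)}$ be a sequence of kernels \eqref{def:Kn} converging to $K$, or let $K^{(j)}=K$. Let $E_j$ be Sturm planes which are admissible for $K^{(j)}$, on domains which eventually contain every compact set. Then, along a subsequence, suitable bases of $E_j$ converge locally uniformly to a basis of a Sturm plane on $\R^2$ which is admissible for $K$.
\end{prop}

\begin{proof}
Fix a large square $\cC$ centered at $0$. Constants may depend on $\cC$, but not on $j$, which is large. Let $f_1,f_2$ be a basis of $E_j$ with $W:=[f_1,f_2]>0$, and put $Y_f:=(|f|+|\partial_xf|)/W$ for $f\in E_j$. We first show that
\begin{equation}\label{eq:doubling}
\sup_{\cC}Y_f\leq C\e^{-3}\sup_{B_\e(Q)}Y_f,\qquad Q\in\cC,\quad0<\e\leq\tfrac14.
\end{equation}
Let $F$ be $K^{(j)}(\cdot,Q)$ or $\partial_yK^{(j)}(\cdot,Q)$. The value of $[f,F]/W$ at $P$ is a fixed linear function of $\pi_F(P)$. By \eqref{def:adm}, its modulus outside $B_\e(Q)$ is at most its maximum on $\partial B_\e(Q)$, where the jet of $F$ is $\O(\e^{-3})$. For $P\in\cC\setminus B_{1/2}(Q)$, the jets of the two functions $F$ form a uniformly invertible matrix, by \eqref{def:Delta}. This bounds $Y_f(P)$ as required. For the remaining $P$, we apply this bound twice, in a larger square, passing through a square $B_{1/4}(Q')$ far from $\cC$.

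Multiplying the basis by $\lambda>0$ divides $Y_{f_1}$ and $Y_{f_2}$ by $\lambda$. We can therefore choose the basis so that $1\leq\sup_{B_{1/4}(0)}Y_f\leq2$ for all $f=f_1\cos\theta+f_2\sin\theta$. With $Z:=f_1+if_2$, \eqref{eq:doubling} gives
\begin{equation}\label{eq:two}
|Z|+|\partial_xZ|\leq CW\ \text{ on }\cC,\qquad\qquad\sup_{B_\e(Q)}Y_f\geq c\e^3\ \text{ for all such }f.
\end{equation}
Since $W\leq|Z||\partial_xZ|\leq CW^2$, we have $W\geq c$ on $\cC$. It remains to bound $Z$ in the interior of $\cC$.

Let $d(\cdot)$ be the distance to $\partial\cC$ in the maximum norm, and let $\gamma>0$. Let $Q$ maximize $d^\gamma|Z|$ on $\cC$, and put $A:=|Z(Q)|$ and $d:=d(Q)$. Write $a\lesssim b$ if $a\leq Cd^{-C'}b$, where $C$ may depend on $\gamma$ but $C'$ is an absolute constant. It suffices to prove $A\lesssim1$, because we may then choose $\gamma=C'$.

We have $|Z|\leq2^\gamma A$ on $B_{d/2}(Q)$, so by (F1) the derivatives of $Z$ up to order three are $\lesssim A$ on $B_{d/4}(Q)$. Rotate the basis so that $Z(Q)=A$. Then $f_1\geq A/2$ on $B:=B_{cd^2}(Q)$ for a small constant $c$. On $B$, the function $g:=f_2/f_1$ and its derivatives up to order three are $\lesssim1$, and
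\[
g(Q)=0,\qquad\partial_xg=\frac W{f_1^2},\qquad\partial_sg=\frac12\partial_x^2g+\frac{\partial_xf_1}{f_1}\,\partial_xg.
\]
We may assume that $A^{-1/8}<cd^2\leq\frac14$, since otherwise we are done. By \eqref{eq:two} with $f=f_1$, every square of side $2\e$ in $B$ contains a point where $W\lesssim A\e^{-3}$. Hence $0<\partial_xg\lesssim A^{-1}\e^{-3}+\e$ on $B$, and the choice $\e=A^{-1/4}$ gives $\partial_xg\lesssim A^{-1/4}$. A difference quotient with step $A^{-1/8}$ then gives $|\partial_x^2g|\lesssim A^{-1/8}$. It follows that $|\partial_sg|\lesssim A^{-1/8}$, and so $|g|\lesssim A^{-1/8}$ on $B$. Thus the jet of $f_2=gf_1$ is $\lesssim A^{7/8}$ on $B$. On the other hand, $W\geq A/C$ on $B$ by \eqref{eq:two}. Using \eqref{eq:two} with $f=f_2$, we arrive at $1\lesssim\sup_BY_{f_2}\lesssim A^{-1/8}$, that is, $A\lesssim1$.
\end{proof}

\section{Convergence of the Kernels: Proof of Theorem \ref{thm:compact}}\label{sec:compact}

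In this section, Assumptions 1 and 2 are in force. The two-point function controls the product $K_n(P,Q)K_n(Q,P)$. We will obtain an upper bound on the first factor from a lower bound on the second. Define $\Delta_n$ from $K_n$ as in \eqref{def:Delta}.

\subsection{A Lower Bound}
\begin{lemma}\label{lem:lower}
Let $P_0\neq Q_0$. There is $c>0$ such that $\Delta_n\geq c$ in a fixed neighborhood of $(P_0,Q_0)$ for all large $n$.
\end{lemma}

\begin{proof}
By continuity we may assume $s\neq t$. The \emph{mass} of a set of families of paths will refer to the product of unnormalized Brownian bridge measures, a single bridge from $Q$ to $P$ having total mass $p(P-Q)$. By the Karlin--McGregor formula \cite{KM}, the families of $n$ disjoint paths with our endpoints have mass $\det G$.

We first interpret $\Delta_n$ as a mass. Let $P_1:=P$, $P_2:=(s,x+\e)$, $Q_1:=Q$ and $Q_2:=(t,y+\e)$. Add $Q_1,Q_2$ to the starting points and $P_1,P_2$ to the ending points. By Schur's formula, the matrix of transition densities between the enlarged sets has determinant $\det G\cdot\det[K_n(P_k,Q_l)]_{k,l=1}^2$. By the switching argument of \cite{KM}, this is the mass of the families of $n+2$ paths with disjoint graphs which join the two sets, counted with the sign of the permutation that they induce.

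If no path passes between $P_1$ and $P_2$ or between $Q_1$ and $Q_2$, then two neighboring paths are removed at time $s$ and two are inserted at time $t$, so the permutation is even. The other families have mass $\O(\e^3)$ for fixed $n$. Indeed, the density of the positions at the times $s$ and $t$ is a product of three Karlin--McGregor determinants. It is $\O(\e^2)$ with Gaussian decay, and one of the positions is confined to an interval of length $\e$. Therefore
\begin{equation}\label{eq:mass}
\Delta_n(P,Q)\det G=\lim_{\e\to0}\e^{-2}\mathcal Z_\e,
\end{equation}
where $\mathcal Z_\e$ is the total, unsigned mass of the disjoint families of $n+2$ paths.

Next we choose an event on which paths can be rerouted. Take $\tau\geq1$ and $L$ so large that the rectangle $[-\tau,\tau]\times[-L,L]$ contains $P_0,Q_0$ in its interior and, with positive probability, meets at least two curves of $\cL$. Fix a realization with this property in the support of the law of $\cL$, and let $\gamma_1<\dots<\gamma_q$, $q\geq2$, be its curves which meet the rectangle. Choose continuous functions $g_-<\min(\gamma_1,-L)$ and $g_+>\max(\gamma_q,L)$ on $[-\tau,\tau]$ such that the closed region $\Lambda$ between their graphs meets no other curve. For small $\delta>0$, let $\mathcal A_n$ be the following event: exactly $q$ of the paths $X_i$ meet $\Lambda$, they stay strictly between $g_-$ and $g_+$, and their positions $\mathbf x^\pm$ at the times $\pm\tau$ are within $\delta$ of $(\gamma_k(\pm\tau))_{k\leq q}$. This event occurs whenever the configuration lies in a small neighborhood of the chosen realization. By Assumption 2, $\P(\mathcal A_n)\geq c(\delta)>0$ for large $n$.

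By the Markov property at the times $\pm\tau$,
\[
\P(\mathcal A_n)\det G=\int O_n(\mathbf x^-,\mathbf x^+)\,I(\mathbf x^-,\mathbf x^+)\,d\mathbf x^-d\mathbf x^+.
\]
Here the integral is over the $\delta$-neighborhoods, $I\leq1$ is the mass of $q$ disjoint paths in $\Lambda$ from $\mathbf x^-$ to $\mathbf x^+$, and $O_n$ is the mass of everything else. In the same way, $\mathcal Z_\e\geq\int O_nI_\e$, where $I_\e$ is the mass of $q+2$ disjoint paths in $\Lambda$ which join $\mathbf x^-,Q_1,Q_2$ to $\mathbf x^+,P_1,P_2$. The quantity $I_\e$ does not depend on $n$. In view of \eqref{eq:mass}, it suffices to show that $I_\e\geq c\e^2$, uniformly in $\mathbf x^\pm$ and in $(P,Q)$ near $(P_0,Q_0)$.

Take small disjoint squares around $P_0$ and $Q_0$, and draw $q+2$ disjoint continuous graphs between $g_-$ and $g_+$ as follows. Two lead from $\gamma_1(-\tau),\gamma_2(-\tau)$ to the earlier side of the square around $P_0$. Two lead from the later side of the square around $Q_0$ to $\gamma_1(\tau),\gamma_2(\tau)$. The others join $\gamma_k(-\tau)$ to $\gamma_k(\tau)$, $k\geq3$, and pass above these four and above the squares. No graph meets a square, except at the stated endpoints. If $\delta$ is small, the paths in thin disjoint tubes around these graphs have mass bounded below. Inside each square, two disjoint paths have to connect two separated points with $P_1,P_2$, or with $Q_1,Q_2$. Their mass is a $2\times2$ determinant of Dirichlet heat kernels. By Hopf's boundary lemma it is at least $c\e$, uniformly for $P$ and $Q$ in the concentric squares of half the size. Hence $I_\e\geq c\e^2$.
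\end{proof}

\subsection{Proof of Theorem \ref{thm:compact}}
Fix a compact interval $J$ and $\tau>0$. By Assumption 2, the numbers of paths in $J$ at the times $t\in[-\tau,\tau]$ form a tight family, uniformly in $n$. By Lemma \ref{lem:Bernoulli}, their variances are at most their means. Chebyshev's inequality shows that the means are bounded, and by \eqref{eq:product} the functions $K_n(P,Q)K_n(Q,P)$ are bounded in $L^1_{\rm loc}(\R^2\times\R^2)$.

Let $P_0\neq Q_0$. By Lemma \ref{lem:lower}, there is a closed cube $\cC\subset\R^4$ around $(P_0,Q_0)$, disjoint from the diagonal, on which $\Delta_n(Q,P)\geq c$. Put $f(P,Q):=K_n(P,Q)$ and $g(P,Q):=K_n(Q,P)$. Both are caloric in one argument and backward caloric in the other, so (F1) applies to them. Let $d(\cdot)$ be the distance to $\partial\cC$, let $w\in\cC$ maximize $d^\gamma|f|$, and put $A:=|f(w)|$ and $d:=d(w)$. We use the notation $\lesssim$ from the proof of Proposition \ref{prop:Harnack}. As there, $|f|\geq A/2$ on a cube of side $cd^2$ around $w$. The $L^1$ norm of $g$ on this cube is therefore at most $C/A$. By (F1), $g$ and its first two derivatives at $w$ are $\lesssim1/A$. The lower bound on $\Delta_n$ now gives $A\lesssim1$. For a suitable absolute $\gamma$, it follows that $d^\gamma|f|\leq C$ on $\cC$.

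Thus $R_n$ is locally bounded off the diagonal. As $R_n(\cdot,Q)$ is caloric, the maximum principle on $B_1(Q)$ bounds it near the diagonal as well. By (F1), every subsequence of $R_n$ has a further subsequence which converges locally uniformly. The limit satisfies \eqref{def:Delta} by Lemma \ref{lem:lower}. Finally, all moments of the numbers of paths in bounded intervals are bounded, by Lemma \ref{lem:Bernoulli}. Hence the correlation functions of $\cL$ are the limits of those of the finite systems, which are the determinants of $K$.\qed

\section{The Rank Bound: Proof of Theorem \ref{thm:main} (1)}\label{sec:rank}

Let $K$ be a limit kernel, and let $R_n\to R$ along a subsequence. Then $D_n$ converges with all derivatives to $D:=(\partial_x+\partial_y)R=(\partial_x+\partial_y)K$, and $N_n$ and its derivatives are locally bounded.

\begin{lemma}\label{lem:simple}
For every jet functional $\ell$, the function $D\ell$ either vanishes identically or has no multiple zero. The same holds for $mD$, for every jet functional $m$.
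\end{lemma}

\begin{proof}
Let $\ell$ be based at $Q_0$. By Lemma \ref{lem:adm} and Proposition \ref{prop:Harnack}, the planes $\mathcal D_n(Q_0)$ converge along a subsequence to a Sturm plane. This plane contains $D\ell=\lim D_n\ell$. For $mD$, reverse time.
\end{proof}

The following lemma is the central step.

\begin{lemma}\label{lem:key}
One can assign to every point $P$ a non-zero jet functional $m_P$ at $P$, and to every point $Q$ a non-zero jet functional $\ell_Q$ at $Q$, such that
\[
m_PD\,\ell_Q=0\qquad\text{for all }P,Q\in\R^2.
\]
\end{lemma}

\begin{proof}
For finite $n$, let $m$ and $\ell$ be the functionals $[\,\cdot\,,U_{2n}](P)$ and $[\,\cdot\,,V_n](Q)$, normalized to have norm one. Note that $m$ depends only on $P$, and $\ell$ only on $Q$. By Lemma \ref{lem:sign}, the numbers $m(U_k)$ have one sign for all $k<2n$, while the numbers $\ell(V_k)$ have one sign for $k<n$ and the opposite sign for $k>n$. Consequently,
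\[
(mM^{\rm in}\ell)\,(mM^{\rm out}\ell)\leq0.
\]
By Lemma \ref{lem:sym}, this reads $(T\,mD_n\ell-mN_n\ell)(S\,mD_n\ell+mN_n\ell)\leq0$, and hence
\begin{equation}\label{eq:key}
|mD_n\ell|\leq\frac{|mN_n\ell|}{\min(S,T)}.
\end{equation}
The right-hand side tends to zero by Assumption 1. We let $m_P$ and $\ell_Q$ be the limits of $m$ and $\ell$ along one fixed non-principal ultrafilter on the subsequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (1)]
Two functions which are both annihilated by all the $m_P$, or both by all the $\ell_Q$, have identically vanishing Wronskian. We combine this observation with (F4) and Lemma \ref{lem:simple}.

Suppose that $D\ell_Q\equiv0$ for all $Q$. Then all the functions $D(P,\cdot)$ are proportional, and $D$ has rank at most one. The same holds if $m_PD\equiv0$ for all $P$.

Otherwise, there are functions $u=D\ell_{Q_1}$ and $v=m_{P_1}D$ which are not identically zero, and so have no multiple zeros. By Lemma \ref{lem:key}, $u$ is annihilated by all the $m_P$, and every function $m_PD$ is annihilated by all the $\ell_Q$. So every $m_PD$ is a multiple of $v$. Choose $Q_0$ with $v(Q_0)\neq0$. For each $Q$, the function
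\[
D(\cdot,Q)-D(\cdot,Q_0)\frac{v(Q)}{v(Q_0)}
\]
is then annihilated by all the $m_P$, and hence is a multiple of $u$. Thus all the functions $D(\cdot,Q)$ lie in the span of $u$ and $D(\cdot,Q_0)$.

In all cases, $D$ has rank $r\leq2$, and we obtain \eqref{eq:main} with linearly independent $u_k$ and $v_k$. If $r=1$, the statement about multiple zeros is Lemma \ref{lem:simple}. If $r=2$, the span of $v_1,v_2$ has a basis of the form $D(P',\cdot),D(P'',\cdot)$. By Lemma \ref{lem:simple} and (F4), $[v_1,v_2](Q)\neq0$ for some $Q$. Every combination of $u_1,u_2$ is then of the form $D\ell$ with $\ell$ based at $Q$, and Lemma \ref{lem:simple} applies to it. The argument for $v_1,v_2$ is symmetric.
\end{proof}

\section{The Sine Case: Proof of Theorem \ref{thm:main} (2) and Corollary \ref{cor:MA}}\label{sec:sine}

The kernels \eqref{def:sine} clearly have $r=0$. Conversely, let $K$ be a limit kernel with $D=0$. The heat equations give
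\begin{equation}\label{eq:time}
(\partial_s+\partial_t)R=\tfrac12(\partial_x-\partial_y)(\partial_x+\partial_y)R.
\end{equation}
Hence $R(P,Q)=\kappa(P-Q)$ for a function $\kappa$ which is caloric on $\R^2$. We put $k:=\kappa-p$ and $e_z(s,x):=e^{zx+z^2s/2}$. In this section, primes denote derivatives in $x$.

\subsection{An Admissible Plane of Exponentials}
\begin{lemma}\label{lem:exp}
There are real constants $\alpha,\beta$ such that the caloric solutions of $f''=\alpha f'+\beta f$ on $\R^2$ form an admissible Sturm plane for $K$.
\end{lemma}

\begin{proof}
For any real $\alpha,\beta$, the function $k''-\alpha k'-\beta k$ has at most one multiple zero of finite order in $\R^2\setminus\{0\}$. Indeed, it is a limit as $\e\to0$ of elements of $E(0)+E((0,\e))$, so this follows from Lemma \ref{lem:Sturm} (1) and (F3).

Let $Q_j\to\infty$. By Proposition \ref{prop:Harnack}, the planes $E(Q_j)$, which are spanned by $k(\cdot-Q_j)$ and $k'(\cdot-Q_j)$, converge along a subsequence to an admissible Sturm plane $E$ on $\R^2$. Along a further subsequence, suitable multiples of $k(\cdot-Q_j)$ converge to some $g\in E\setminus\{0\}$. Then also $g'\in E$.

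Suppose first that $g$ and $g'$ are linearly independent. Given $P=(s,x)$, there are unique $\alpha,\beta$ such that $g''-\alpha g'-\beta g$ has a multiple zero at $P$. If its order were finite, then by (F3) the function $k''-\alpha k'-\beta k$ would have a multiple zero of finite order near $P-Q_j$ for all large $j$. This is impossible. By analyticity, $g''=\alpha g'+\beta g$ on the whole line of time $s$, so $\alpha$ and $\beta$ are smooth functions of $s$ alone. Applying the heat operator gives $(\partial_s\alpha)g'+(\partial_s\beta)g=0$. Thus $\alpha,\beta$ are constant, and $E$ is as required.

Otherwise, $g$ is a multiple of $e_\lambda$ with $\lambda\in\R$. Complete $e_\lambda$ to a basis $e_\lambda,h$ of $E$ with positive Wronskian $W=e_\lambda(h'-\lambda h)$. By Widder's theorem \cite{Wid}, a non-negative function which is caloric on $\R^2$, or on a half-plane $\{s<0\}$, equals $\int e_z\,d\mu(z)$ for a unique measure $\mu$ on $\R$. We apply this to $h'-\lambda h$. As $K$ is translation invariant, all translates of $E$ are admissible, and Proposition \ref{prop:Harnack} implies that $W'/W$ is bounded. Hence $z:=\sup\operatorname{supp}\mu$ is finite. Translate $E$ so that the point $(0,j)$ moves to the origin, and let $j\to+\infty$. A subsequence converges to an admissible Sturm plane which contains $e_\lambda$ and whose Wronskian is a multiple of $e_\lambda e_z$. Its elements solve $(\partial_x-z)(\partial_x-\lambda)f=0$.
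\end{proof}

\subsection{Proofs of Theorem \ref{thm:main} (2) and Corollary \ref{cor:MA}}
\begin{proof}[Proof of Theorem \ref{thm:main} (2)]
Let $f_1,f_2$ be a basis of the plane from Lemma \ref{lem:exp}, and let $z_1,z_2$ be the roots of $z^2=\alpha z+\beta$. By \eqref{def:adm} with $F=k$,
\begin{equation}\label{eq:growth}
|k|\leq C(|f_1|+|f_2|)\qquad\text{outside }B_1(0).
\end{equation}
Since $k=\kappa$ for $s\leq0$, the same bound holds for $\kappa$ on the whole half-plane $\{s\leq0\}$. Let $\mathcal K_L$ be the operator on $L^2([0,L])$ with kernel $\kappa(0,x-y)$. By Lemma \ref{lem:Bernoulli}, its spectrum lies in $[0,1]$. The transformation \eqref{eq:Galilei} preserves this property and the function $p$, and it shifts $z_1,z_2$ by $-\e$. We may thus assume that $z_1+z_2=0$.

Suppose that the roots are real. If $z_1\neq0$, Widder's theorem applied to $C(e_{z_1}+e_{z_2})\pm\kappa$ shows that $\kappa$ is a combination of $e_{z_1}$ and $e_{z_2}$ for $s\leq0$. If $z_1=0$, then $|\kappa|\leq C(1+|x|)$ for $s\leq0$, and the interior estimates on large parabolic rectangles give $\kappa''=0$ there. In both cases $\mathcal K_L$ has rank at most two. Its trace $L\kappa(0)$ thus lies in $[0,2]$ for all $L$, so $\kappa(0)=0$. Then $\kappa(0,\cdot)$ is odd, and
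\[
0\leq\operatorname{Tr}\mathcal K_L^2=-\int_0^L\!\!\int_0^L\kappa(0,x-y)^2\,dx\,dy.
\]
So $\kappa(0,\cdot)\equiv0$, which contradicts \eqref{def:Delta}.

Therefore $z_{1,2}=\pm i\eta$ with $\eta>0$. By \eqref{eq:growth}, $\kappa(s,\cdot)$ is bounded, locally uniformly in $s$. Its Fourier transform is thus the distribution $e^{-s\xi^2/2}\,\widehat\kappa(\xi)$, where $\widehat\kappa$ is the transform of $\kappa(0,\cdot)$. Moreover,
\[
\|\kappa(s,\cdot)\|_\infty\leq Ce^{-\eta^2s/2}\quad(s\leq0),\qquad\quad\|\kappa(s,\cdot)-p(s,\cdot)\|_\infty\leq Ce^{-\eta^2s/2}\quad(s>1).
\]
We test the transforms against $e^{s\xi^2/2}\theta(\xi)$ with $\theta\in C_c^\infty(\R)$. If $\theta$ is supported in $\{|\xi|>\eta\}$, the first bound and $s\to-\infty$ give $\langle\widehat\kappa,\theta\rangle=0$. If $\theta$ is supported in $\{|\xi|<\eta\}$, the second bound and $s\to+\infty$ give $\langle\widehat\kappa-1,\theta\rangle=0$. As $\kappa(0,\cdot)$ is real and bounded, it follows that
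\[
\kappa(0,x)=\frac{\sin\eta x}{\pi x}+ce^{i\eta x}+\bar ce^{-i\eta x}
\]
for some $c\in\mathbb C$. The sine kernel has operator norm at most one. So $\mathcal K_L/L$ is within $\O(1/L)$ in norm of a normal operator with spectrum $\{0,c,\bar c\}$, and it has an eigenvalue tending to $c$ as $L\to\infty$. This forces $c=0$, and we obtain \eqref{def:sine} with $z=i\eta$. Undoing \eqref{eq:Galilei} adds a real number to $z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:MA}]
By \eqref{eq:Wigner}, on the diagonal $P=Q$ we have
\[
D=H_{xx},\quad\partial_xD=\tfrac12H_{xxx}+H_{tx},\quad\partial_yD=\tfrac12H_{xxx}-H_{tx},\quad\partial_x\partial_yD=\tfrac14H_{xxxx}-H_{tt}.
\]
The right-hand side of \eqref{eq:MA} minus the left-hand side thus equals $D\,\partial_x\partial_yD-\partial_xD\,\partial_yD$. This is zero if $r\leq1$. If $r=2$, it equals $[u_1,u_2][v_1,v_2]$, which vanishes nowhere.

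If $H_x$ is constant on an open set, then \eqref{eq:MA} holds there, so $r\leq1$. For $r=1$ we would have $u_1v_1=H_{xx}=0$ on this set, although $u_1$ and $v_1$ have no multiple zeros. Hence $r=0$.
\end{proof}

\section{The Airy and Pearcey Cases: Proof of Theorem \ref{thm:criterion}}\label{sec:AP}

Let $K$ be a limit kernel with $H=H_*$. Write $K_*=R_*-p$ and $D_*:=(\partial_x+\partial_y)R_*$.

\begin{lemma}\label{lem:D}
We have $D=D_*$.
\end{lemma}

\begin{proof}
Let $w$ be the function \eqref{eq:Wigner} associated with $R-R_*$. Since $H=H_*$, both $w$ and $\partial_\xi w$ vanish at $\xi=0$, and so does $\partial_x\partial_\xi^2w=\partial_t\partial_\xi w$. Fix $t$. The kernel $A(x,y):=(D-D_*)((t,x),(t,y))$ corresponds to $\partial_xw$, so it vanishes on the diagonal together with its derivatives up to order two.

By Theorem \ref{thm:main}, the rank $q$ of $A$ is at most three. Suppose that $q\geq1$, and write $A=\sum_{k\leq q}f_k(x)g_k(y)$ with linearly independent analytic $f_k$ and $g_k$. Then $\sum_kf_kg_k^{(l)}\equiv0$ for $0\leq l<q$. The Wronskian of $g_1,\dots,g_q$ is not identically zero, so all $f_k$ vanish, a contradiction. Hence $D=D_*$ at equal times.

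By Theorem \ref{thm:main} (1), the rank of $D$ at equal times is $r$. In the sine case, this gives $r=0$. In the other two cases, $D_*=u_*(P)v_*(Q)$ with non-zero entire solutions $u_*,v_*$ of the two heat equations, which cannot vanish on a whole line of constant time. So $r=1$ and $[u_1,u_*]\equiv[v_1,v_*]\equiv0$. By (F4), $D_*$ is a constant multiple of $D$, and the constant is one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
In the sine case, $K$ has the form \eqref{def:sine} by Lemma \ref{lem:D} and Theorem \ref{thm:main} (2). The parameter $z$ is determined by $H_x=\operatorname{Im}z/\pi$ and $H_t=\operatorname{Im}(z^2)/(2\pi)$.

In the Airy and Pearcey cases we need two properties of \eqref{def:AP}. First, since $|e^{x\omega}|\leq e^{x^2+|\omega|^2/4}$,
\begin{equation}\label{eq:Tych}
|R_*(P,Q)|+|\partial_yR_*(P,Q)|=\O(e^{x^2}),\quad\text{locally uniformly in $s$ and $Q$}.
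\end{equation}
Second, there are vectors $h_j\in\R^2$ such that $R_*(P+h_j,Q+h_j)\to0$ locally uniformly. In the Airy case, take $h_j=(0,j)$ and contours on which $\operatorname{Re}\omega\leq-1$ and $\operatorname{Re}\zeta\geq1$. In the Pearcey case, take $h_j=(-j,0)$ and let $\Gamma$ be the hyperbola $\operatorname{Re}(\omega^2)=j$. On it, $\operatorname{Re}(\omega^4/4-j\omega^2/2)=-j^2/4-(\operatorname{Im}\omega^2)^2/4$, while the integral over $\zeta$ stays bounded.

By Lemma \ref{lem:D} and \eqref{eq:time}, we have $R(P,Q)=R_*(P,Q)+\kappa(P-Q)$ with $\kappa$ caloric on $\R^2$. Since $H=H_*$, we have $\kappa(0)=0$. The translates of $K$ by $h_j$ converge to $k(P-Q)$, where $k:=\kappa-p$, and their densities converge to zero. By \eqref{eq:product}, $k(P)k(-P)=0$ whenever $s\neq0$. As $k(s,0)\to-\infty$ for $s\downarrow0$, analyticity in $x$ gives $s_0>0$ such that
\begin{equation}\label{eq:slab}
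\kappa(s,\cdot)\equiv0\qquad\text{for }-s_0<s<0.
\end{equation}

To extend this to all times, we need a growth bound. Let $Q_0:=(t_0,0)$ with $t_0\in\R$, and let $Q:=(0,1)$. Since $E(Q_0)$ is admissible,
\[
|K(P,Q)|\leq C\big(|K(P,Q_0)|+|\partial_yK(P,Q_0)|\big),\qquad P\notin B_{1/2}(Q)\cup\{Q_0\}.
\]
For $t_0-s_0<s<t_0$, the right-hand side is $\O(e^{x^2})$ by \eqref{eq:slab} and \eqref{eq:Tych}. As $t_0$ is arbitrary, $\kappa=\O(e^{x^2})$ locally uniformly in $s$. By Tychonoff's uniqueness theorem \cite{Wid}, $\kappa$ evolves by Gaussian convolution over short time intervals, and it is therefore analytic in $s$. Now \eqref{eq:slab} gives $\kappa\equiv0$, that is, $K=K_*$.

Finally, suppose that Assumptions 1 and 2 hold. If $H_n\to H_*$, the limit kernel from Theorem \ref{thm:compact} has $H=H_*$ and hence equals $K_*$. Conversely, if $\cL$ is determinantal with kernel $K_*$, then every subsequential limit kernel $K$ has the same correlation functions as $K_*$. These determine $H$. Indeed, with $\rho:=R(Q,Q)$ and $P:=Q+(\e^2,\e)$, we have as $\e\downarrow0$
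\[
K(P,Q)K(Q,P)=-\frac{p(1,1)\,\rho}{\e}+\rho^2-p(1,1)\,(\partial_yR)(Q,Q)+\O(\e).
\]
So $\partial_yR$ is determined on the diagonal, and so is $\partial_xR$, because their sum is the derivative of the density. Thus $H=H_*$ for every subsequential limit, and $H_n\to H_*$.
\end{proof}

\appendix
\section{Correlation functions and counting statistics}\label{app}

By the Karlin--McGregor formula \cite{KM}, the positions at time $t$ have the symmetric density
\[
\frac1{n!\det G}\det[\phi_i(t,x_k)]_{i,k=1}^n\det[\psi_j(t,x_k)]_{j,k=1}^n,
\]
and both determinants are positive for $x_1<\dots<x_n$. By the Eynard--Mehta theorem \cite{EM}, the point process formed by the positions at finitely many distinct times has the correlation functions $\det[K_n(P_k,P_l)]_{k,l}$. We call a line ensemble determinantal with kernel $K$ if the same holds for it with $K$ in place of $K_n$.

If $R$ is caloric in $P$ and backward caloric in $Q$, then
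\begin{equation}\label{eq:Wigner}
w(t,x,\xi):=R\big((t,x+\xi/2),(t,x-\xi/2)\big)\qquad\text{satisfies}\qquad\partial_tw=\partial_x\partial_\xi w.
\end{equation}
The equations \eqref{def:H} say that $H_x=w$ and $H_t=\partial_\xi w$ at $\xi=0$, so they are compatible. Integrating \eqref{eq:Wigner} for $R_n$ over $(-\infty,x]$ shows that $H_n$ satisfies \eqref{def:H} with $R_n$ in place of $R$.

The next lemma is well known for Hermitian kernels. For our kernels it follows from total positivity.

\begin{lemma}\label{lem:Bernoulli}
Let $J$ be a compact interval. The number of paths $X_i$ in $J$ at time $t$ is distributed as a sum of independent Bernoulli variables. Let $K$ be $K_n$ or a limit kernel. Then the operator on $L^2(J)$ with kernel $K((t,x),(t,y))$ has its spectrum in $[0,1]$, and for $s\neq t$,
\begin{equation}\label{eq:product}
\int_J\int_J|K(P,Q)K(Q,P)|\,dx\,dy\leq\mu+2\mu^2,
\end{equation}
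where $\mu$ is the larger of the integrals of the density over $J$ at the times $s$ and $t$.
\end{lemma}

\begin{proof}
We suppress the time $t$. Split $G_{ji}=\int\psi_j\phi_i$ as $G=G_J+G_{J^c}$, according to the domain of integration. Andr\'eief's identity gives $\det G_{J^c}>0$. Together with Jacobi's formula for the minors of an inverse, it also shows that the kernel $L(x,y):=\sum_{i,j}\phi_i(x)(G_{J^c}^{-1})_{ij}\psi_j(y)$ satisfies, for $q\leq n$,
\[
\det[L(x_k,y_l)]_{k,l=1}^q=\frac1{(n-q)!\det G_{J^c}}\int_{(J^c)^{n-q}}\det\phi(\mathbf x,\mathbf z)\,\det\psi(\mathbf y,\mathbf z)\,d\mathbf z.
\]
Here $\phi(\mathbf x,\mathbf z)$ is the matrix of values of the $\phi_i$ at the $n$ points $(\mathbf x,\mathbf z)$, and similarly for $\psi$. Let $\mathbf x$ and $\mathbf y$ be increasing tuples in $J$. Since $J$ is an interval, the same permutation sorts $(\mathbf x,\mathbf z)$ and $(\mathbf y,\mathbf z)$, so the integrand is non-negative. Thus $L$ is a totally non-negative kernel of finite rank on $J$.

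Totally non-negative matrices have non-negative eigenvalues \cite{GK}. Approximating by Riemann sums, we see that the eigenvalues $\lambda$ of $G_{J^c}^{-1}G_J$ are non-negative. The non-zero eigenvalues of $K_n$ on $L^2(J)$ are those of $G^{-1}G_J$, and so are of the form $\lambda/(1+\lambda)\in[0,1]$. The generating function $\det(I+(\theta-1)K_n)_{L^2(J)}$ of the number of paths in $J$ is therefore that of a sum of independent Bernoulli variables.

In particular, the second moments of these numbers at the times $s$ and $t$ are at most $\mu+\mu^2$. The product $K_n(P,Q)K_n(Q,P)$ equals the product of the densities minus the two-point function, so the Cauchy--Schwarz inequality gives \eqref{eq:product}. This inequality passes to limit kernels. So does the statement on the spectrum, by Hurwitz's theorem applied to the Fredholm determinants.
\end{proof}

\end{document}
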